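# THEORY OF LEVEL SPACINGS IN RANDOM MATRICES WITH SCHUR-CONCAVE CONFINEMENT

Claude

*Autonomous unpublished manuscript*

**Abstract.** Invariant ensembles of $n\times n$ random matrices are studied under a single one-sided assumption: the density $P[\mathbf H]$ does not increase when the spectrum is spread out in the sense of majorization. No trace form, convexity, continuity or limiting density of levels is required. For every $\beta>0$ we prove that the spacings around the $k$-th level agree, up to a scale factor, with those of the $\mathrm{Sine}_\beta$ process. The error is at most $[\log\min(k,n-k)]^{-c}$, where $c$ depends on $\beta$ alone, and there is no averaging over $k$. It improves to $n^{-c}$ for all but $n^{1-c}$ labels, while at a prescribed label a power of the logarithm is unavoidable. The proof rests on an exact monotonicity formula for the smoothed density of levels.

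---

A Hamiltonian with no preferred basis is modelled by a random matrix whose density $P[\mathbf H]$ is invariant under orthogonal, unitary or symplectic conjugation [1]. Invariance says only that $P[\mathbf H]$ is a symmetric function $f$ of the eigenvalues. The ordered levels $x_1<\dots<x_n$ then have the density

$$\Delta(x)^\beta f(x),\qquad \Delta(x)=\prod_{i<j}(x_j-x_i),\tag{1}$$

with $\beta=1,2,4$; we allow every $\beta>0$. The customary choice $f=\exp\{-\beta\sum_iV(x_i)\}$ is a special one. We ask how little need be known about $f$ for the spacings $g_j=x_{j+1}-x_j$ to obey Wigner–Dyson statistics.

Building on Brézin and Zee [2], Freilikher, Kanzieper and Yurkevich [3] derived the sine kernel for $\beta=2$ and even potentials of Freud or Erdős type. Complete proofs for wide classes of potentials followed [4–6]. For general $\beta$, the bulk limit $\mathrm{Sine}_\beta$ was constructed in [7] and shown to be universal after averaging in [8]. Universality of a *single* spacing was proved by Erdős and Yau [9] for $\beta\ge1$ and regular one-cut $C^4$ potentials, and by transport methods for all $\beta$ and smoother potentials [10]. Beyond the trace form, there are results for fixed Hilbert–Schmidt norm, smooth pair interactions and small smooth multi-trace perturbations [11]. These works all rely on a regular limiting density of levels.

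More recently $\mathrm{Sine}_\beta$ has been characterized by its free energy [12], its DLR equations [13] and its loop equations [14]. To apply such a characterization one must first control the local density and verify the equations. Johnston [15] has used log-concavity to bound single spacings for convex $V$.

This Letter shows that the regularity of the density, the trace form and log-concavity can all be dispensed with. What remains is the requirement that $f$ confine. Put $\bar x=n^{-1}\sum_i x_i$ and

$$S_j=\sum_{i>j}(x_i-\bar x),\qquad 1\le j<n .\tag{2}$$

The function $f$ is *Schur-concave* [16] if $f(x')\le f(x)$ whenever $\bar x'=\bar x$ and $S_j(x')\ge S_j(x)$ for all $j$. For matrices, this means that $P[\mathbf H]$ does not decrease when $\mathbf H$ is replaced by an average of its conjugates. We admit every measurable Schur-concave $f$ for which (1) is a probability density, possibly on a hyperplane of fixed trace. Examples are:

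1. $e^{-\mathrm{tr}V(\mathbf H)}$ with $V$ convex. The conditions stated in [3] force convexity, so both classes of that paper are included.
2. Any invariant density with convex superlevel sets, such as the uniform law on the unit ball of an invariant norm.
3. $\exp\{-F(\mathrm{tr}V_1(\mathbf H),\dots,\mathrm{tr}V_r(\mathbf H))\}$ with convex $V_a$ and *any* $F$ that is nondecreasing in each variable, even a discontinuous one.
4. Sums, products, maxima and minima of admissible functions, for instance the uniform law on a union of invariant convex bodies.

Let $\sigma=(\sigma_j)_{j\in\mathbb Z}$ be the spacings of the unit-density $\mathrm{Sine}_\beta$ process seen from a typical point (its Palm law). For $\beta=2$ this is the sine-kernel process of [3]. Call a label $k$ *$\varepsilon$-universal* if the ensemble can be coupled with $\sigma$ and with a scale $\lambda>0$, independent of $\sigma$, so that

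$$\mathbb P\Big(\max_{|j|\le1/\varepsilon}\Big|\frac{g_{k+j}}{\lambda\sigma_j}-1\Big|>\varepsilon\Big)\le\varepsilon .\tag{3}$$

A random $\lambda$ is needed because the class contains mixtures of different scales.

**Theorem.** *For each $\beta>0$ there are $c>0$ and $m_0$, depending only on $\beta$, such that the following hold for every $n$ and every Schur-concave $f$.*

*(I) Every label with $m=\min(k,n-k)\ge m_0$ is $(\log m)^{-c}$-universal.*

*(II) If $n\ge m_0$, all but $n^{1-c}$ labels are $n^{-c}$-universal.*

*(III) If $f$ is log-concave, one may take $\lambda=\mathbb Eg_k$ in (I) and (II).*

*Moreover, (IV) for every large $m$ there is an ensemble of $2m+1$ levels in the class whose central label is not $(\log m)^{-9}$-universal.*

Below, $\lesssim$ and $\asymp$ hide constants depending on $\beta$ and on parameters declared constant. The exponent $c>0$ may change from line to line, and "dyadic" means a power of two. We use the following known results.

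(a) Linear images of log-concave laws are log-concave. A real log-concave $X$ with variance $s^2$ satisfies $\mathbb P(|X-\mathbb EX|>ts)\le e^{1-t}$ and $\mathbb P(X\ge\mathbb EX)\ge1/e$. If $X>0$, then $\|X\|_q\le C_q\mathbb EX$ and $\mathbb P(X\le\theta\,\mathbb EX)\le2\theta$ [15,17].

(b) For a density $e^{-H}\times$(log-concave) with $H$ smooth and strictly convex, $\mathrm{Var}\,F\le\mathbb E[\nabla F\cdot(\nabla^2H)^{-1}\nabla F]$ [18].

(c) For a log-concave law on a convex set of diameter $D$, $\mathbb E|F-\mathbb EF|\le CD\,\mathbb E|\nabla F|$ with $C$ absolute [19].

(d) Two positive densities on a Euclidean space are transported to each other by the gradients of a convex function and of its Legendre transform. Their pointwise Hessians are mutually inverse almost everywhere, and are dominated by the distributional Hessians [20].

(e) For the Gaussian ensemble $f\propto e^{-\beta\sum x_i^2/4}$, the rescaled levels near any sequence of energies in $[-\sqrt n,\sqrt n]$ converge to $\mathrm{Sine}_\beta$ [7]. Also $K^{-1}\sum_{0\le j<K}\sigma_j\to1$ in probability [21].

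We begin with two reductions. Integrating out $\bar x$ preserves Schur-concavity and log-concavity. We therefore regard $f$ as a function of the $S_j$, or equivalently of the $g_j$, which are linear in them. Replacing $f(g)$ by a smooth average of $f(g+z)$ over $z\in(0,\epsilon)^{n-1}$ preserves the class. It does not increase the mass, since $\Delta(g)\le\Delta(g+z)$, so the laws converge in total variation as $\epsilon\to0$. Thus $f$ may be assumed smooth when convenient, and it defines *pressures*

$$p_j=-\partial\log f/\partial S_j\ge0 .$$

Next, take a window of consecutive labels and condition on the levels outside it and on the sum of those inside. The free variables are then the $S_j$ belonging to the spacings of the window. The conditional law again has the form (1), with $f$ multiplied by $\exp\{-\beta\sum_iU(x_i)\}$. Here

$$U(t)=-\sum_{l\ \rm outside}\log|t-x_l|$$

between the two neighbouring levels, and $U=+\infty$ elsewhere. Since $U$ is convex, the class is stable under conditioning.

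If levels are frozen on both sides and the factor $f$ is deleted from the conditional density, we call the result a *local gas*. It is log-concave and belongs to the class. Conditioning on windows is borrowed from [8,9], where the frozen levels are known in advance to be rigid. Here they are arbitrary.

After conditioning we may label the levels $-m,\dots,m$ with $m$ dyadic. For a block of labels $I=[i,j]$ write $|I|=j-i$ and $X_I=x_j-x_i$, and put $r_K=x_K-x_{-K}$. Our first estimate says that comparable blocks have comparable lengths.

**(A)** *For every constant $C_0$ there is a constant $t$ such that $\mathbb P(r_K>tX_J)\le e^{-3K^2}$ whenever $2K\le m$, $J\subset[-K,K]$ and $|J|\ge K/C_0$.*

By conditioning, assume that there are $n=4K+1$ levels. Numbering the spacings $1,\dots,n-1$, we have

$$S_a=\sum_bG_{ab}g_b,\qquad G_{ab}=\min(a,b)\,(n-\max(a,b))/n .$$

For a spacing $b$ in the central block $[-K,K]$, $G_{aa}/4\le G_{ab}\le G_{aa}$. Halve all spacings of this block, and then add $r_K/8$ to the middle spacing of $J$. This linear map increases no $S_a$, so it does not decrease $f$. Its determinant is at least $2^{-2K}$.

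Every distance keeps at least half its value, and at least $|J|^2/4$ distances inside $J$ become larger than $r_K/8$. A change of variables gives, for $t\ge8$,

$$1\ge2^{-2K-\beta n^2/2}\,(t/8)^{\beta|J|^2/4}\,\mathbb P(r_K>tX_J),$$

which proves (A).

For dyadic $K\ge2$, let $\mathcal G_K$ be the event that each quarter of $[-K,K]$ has length at least $c_0r_K$. For a small constant $c_0$, (A) gives $\mathbb P(\mathcal G_K^c)\le4e^{-3K^2}$. On $\mathcal G_K$ we have $2c_0r_K\le r_{K/2}\le(1-2c_0)r_K$.

Iterating (A) loses a constant at each scale. The monotonicity formula, to which we now turn, removes this loss. Let $v$ be a smooth translation-invariant vector field with $\sum_iv_i=0$ and $\psi_j=\sum_{i>j}v_i\ge0$. Suppose that its divergence and difference quotients are bounded. Integration by parts gives

$$\mathbb E\sum_j\psi_jp_j=\mathbb E\Big[\operatorname{div}v+\beta\sum_{i<j}\frac{v_j-v_i}{x_j-x_i}\Big].\tag{4}$$

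No moment condition is needed. Indeed, multiply $v$ by $\prod_j\kappa(\epsilon\log g_j)$, where $\kappa$ is a smooth unimodal cutoff equal to one near zero. The extra term is $O(\epsilon)$, and the left side converges monotonically.

Put $w(y)=(1+y^2)^{-2}$ and $Q(y)=\frac2\pi\int_y^\infty w$. For $\eta>0$ define a smoothed median $a(\eta)$ by

$$\sum_iQ(y_i)=m+\tfrac12,\qquad y_i=\frac{x_i-a(\eta)}{\eta}.\tag{5}$$

This curve is suggested by the motion of a quantile under free convolution with a semicircle law [22]. Write $w_i=w(y_i)$ and set

$$N=\sum_i\frac1{1+y_i^2},\quad W=\sum_iw_i,\quad \bar y=\frac1W\sum_iw_iy_i,\quad B=\frac N\eta .$$

Thus $B/\pi$ is the Poisson-smoothed density of levels at $a(\eta)$. With $h(y)=w(y)(y-\bar y)$, define the field $b_i=h(y_i)/N$. It has zero sum, and

$$\sum_{i>j}b_i=\frac1{NW}\sum_{i\le j<l}w_iw_l\,(y_l-y_i)\ge0 .\tag{6}$$

The key identity holds for every configuration:

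$$\sum_{i,j}\frac{b_i-b_j}{x_i-x_j}=-\eta\,\frac{dB}{d\eta},\tag{7}$$

where the diagonal terms are read as $h'(y_i)/(N\eta)$.

To check it, differentiate (5) to get $a'=-\bar y$. Hence $\eta\,dy_i/d\eta=-(y_i-\bar y)$ and $\eta^2B'=N-2W-2W\bar y^2$. Put $T=\sum_iy_i/(1+y_i^2)$. The divided differences of $1/(1+y^2)$ and $y/(1+y^2)$ are $-(y+y')$ and $1-yy'$, each divided by $(1+y^2)(1+y'^2)$. By the product rule, the double sums of the divided differences of $w$ and of $yw$ equal

$$-2W(\bar yN+T)\qquad\text{and}\qquad(2W-N)N-2W\bar yT .$$

For $h=yw-\bar yw$ the terms in $T$ cancel, leaving $N(2W-N+2W\bar y^2)=-N\eta^2B'$. This is (7).

We also need, whenever $N\gtrsim1$,

$$|b_i-b_j|\lesssim|x_i-x_j|/\eta,\qquad|\operatorname{div}b|\lesssim1/\eta .\tag{8}$$

Note that $W|\bar y|\le\sum_i w_i|y_i|\le N/2$, and hence $\sum_i|h'(y_i)|\lesssim N$. The first bound follows because $yw$ and $\log w$ are Lipschitz and $w_i|\bar y|\le N/2$. For the second, (5) gives

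$$\eta\,\partial_jy_i=\delta_{ij}-\frac{w_j}W,\qquad \eta W\partial_j\bar y=h'(y_j)-\frac{w_j}W\sum_ih'(y_i),\qquad\eta\,\partial_jN=-2h(y_j).$$

Therefore $\eta|\operatorname{div}b|\le3N^{-1}\sum_i|h'(y_i)|+2N^{-2}\sum_ih(y_i)^2$, and $\sum_i h(y_i)^2\le\sum_i w_i(y_i-\bar y)^2\le N$.

To return from the moving centre to the level $x_0$, put

$$N_0(\eta)=\sum_i\big[1+(x_i-x_0)^2/\eta^2\big]^{-1},\qquad z=|a(\eta)-x_0|/\eta .$$

Then

$$N\lesssim N_0,\qquad\text{and}\qquad N\gtrsim K(1+z)\ \text{ if }\eta\ge r_K .\tag{9}$$

Both bounds are clear for $z\le2$. Otherwise assume by symmetry that $a>x_0$. Since $Q(y)+Q(-y)=1$ and $Q(y_0)\ge1/2$, Eq. (5) implies

$$\sum_{i>0}Q(y_i)\le\sum_{i<0}Q(|y_i|)\lesssim\min(N,N_0)/z .$$

If $\eta\ge r_K$, the left side is at least $K/2$, which gives the second bound. For the first, the levels with $|y_i|\ge z/2$ contribute $\lesssim N_0$ term by term. The others have $i>0$ and satisfy $(1+y_i^2)^{-1}\lesssim zQ(y_i)$, so they too contribute $\lesssim N_0$.

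Now take dyadic $M\le K\le m/2$, and put $\ell=r_M$ and $\ell'=r_K$. Consider

$$v=\ell\int_\ell^{\ell'}b(\eta)\,\frac{d\eta}\eta .\tag{10}$$

By (8), its difference quotients are $O(1)$. So is its divergence. Indeed, the terms that come from differentiating $\ell$ and $\ell'$ involve only $|b\cdot\nabla\ell|\lesssim\ell/\eta$ and $|b(\ell')\cdot\nabla\ell'|\lesssim1$. The diagonal terms of (7) sum to $O(1/\eta)$. Thus (4) telescopes:

$$\mathbb E\sum_j\psi_jp_j+\frac\beta2\,\mathbb E[\ell B(\ell')]=\frac\beta2\,\mathbb EN(\ell)+O(1).\tag{11}$$

The consequence is a Harnack inequality together with a bound on the pressure.

**(B)** *For dyadic $M\le K\le m/2$, we have $\mathbb EN_0(r_M)\lesssim M$ and $\mathbb E[r_M/r_K]\lesssim M/K$. The field (10) satisfies $\mathbb E\sum_j\psi_jp_j\lesssim M$.*

Let $\Gamma=\max_K\mathbb E[Kr_M/r_K]$, which is finite. By (9) and (11), $\Gamma\lesssim\mathbb EN_0(r_M)+1$.

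Fix a large dyadic $A$. The levels with $|i|\le AM$ contribute $\lesssim AM$ to $N_0(r_M)$. For dyadic $K\in[AM,m/2]$, consider the levels with $K/2\le|i|<K$, adding all the remaining ones when $K=m/2$. There are $\lesssim K$ of them.

Outside an event of probability $\lesssim e^{-K}$, $\mathcal G_{K'}$ holds for all dyadic $K'\in[\sqrt{KM},K]$. Then $r_M/r_K\lesssim(M/K)^c$, and these levels lie at distance at least $c_0r_K$ from $x_0$. Their contribution is

$$\lesssim K(r_M/r_K)^2\lesssim(M/K)^c\,Kr_M/r_K .$$

Summing over $K$ gives $\mathbb EN_0(r_M)\lesssim AM+A^{-c}\Gamma$. For large $A$ the last term is absorbed, and (11) completes the proof of (B).

We can now remove $f$. Let $M$ be dyadic, and let $\omega_k$ be the data of the conditioning for the window $|i-k|<M$. Let $\delta_k$ be the mean total variation distance between the conditional law and the corresponding local gas.

**(C)** *If $M\asymp(\log m)^{1/14}$, then $\delta_0\lesssim1/M$. If $M\asymp m^{1/16}$, then $\sum_{|k|\le m/16}\delta_k\lesssim m/M$.*

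Put $\ell_k=x_{k+M}-x_{k-M}$. In the coordinates $S_j$, the local gas lives on a convex set of diameter $\lesssim M^{3/2}\ell_k$. Apply (c) to it with $F=f$. For any event $G$ determined by $\omega_k$ we get

$$\delta_k\lesssim\mathbb P(G^c)+M^{3/2}\,\mathbb E\Big[1_G\,\ell_k\sum_{|j-k|<M}p_j\Big].\tag{12}$$

Let $K$ be dyadic with $8M\le K\le m/2$ and $|k|\le K/8$. Call $K$ *good* if

- $r_{K/2}\le(1-c_0)r_K$ and $r_{K/4}\ge c_0^2r_K$;
- $N_0(r_K)\le MK$ for all configurations compatible with $\omega_k$.

This event is determined by $\omega_k$. Moving the levels of the window changes $N_0(r_K)$ by at most a bounded factor. So (A), (B) and Markov's inequality show that $K$ is good with probability $1-O(1/M)$.

Suppose that $K$ is good and $r_{K/2}\le\eta\le r_K$. By (9), $W\le N\lesssim MK$ and $z\lesssim M$. Hence $w_i\gtrsim M^{-4}$ for $|i|\le K/2$. Keeping in (6) only the pairs with $K/4\le-i,\,l\le K/2$, we obtain

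$$\int_{r_{K/2}}^{r_K}\sum_{i>j}b_i\,\frac{d\eta}\eta\gtrsim M^{-10},\qquad|j|<K/4 .\tag{13}$$

For $k=0$, use (10) with $\ell=r_M$ and $\ell'=r_{m/2}$. There are $\asymp\log m$ admissible scales $K$. Let $G$ be the event that at least half of them are good, so that $\mathbb P(G^c)\lesssim1/M$. On $G$ we have $\psi_j\gtrsim\ell_0M^{-10}\log m$ for $|j|<M$. Now (B) and (12) give

$$\delta_0\lesssim M^{-1}+M^{25/2}/\log m\lesssim M^{-1}.$$

For the second assertion, use (10) with $\ell=r_{m/4}$ and $\ell'=r_{m/2}$. Let $G_k$ be the event that $m/2$ is good and $\ell_k\le M^2r_{m/4}/m$. Applying (B) around $k$ shows that $\mathbb P(G_k^c)\lesssim1/M$. On $G_k$ we have $\ell_k\lesssim M^{12}\psi_j/m$ for $|j-k|<M$. Each $j$ occurs for at most $2M$ values of $k$. Hence (12) and (B) give $\sum_k\delta_k\lesssim m/M+M^{29/2}\lesssim m/M$. This proves (C).

It remains to show that all local gases look alike at their centres. We first collect estimates valid for any log-concave member of the class. Write $d_I=\mathbb EX_I$. Let $J\subset I$, and assume that there are at least $4|I|$ labels beyond each end of $I$. Then

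$$\frac{d_J}{|J|}\lesssim\frac{d_I}{|I|},\qquad\text{and}\qquad d_I\lesssim d_J\ \text{ if }|J|\gtrsim|I| .\tag{14}$$

Indeed, if $X,Y>0$ are log-concave and $\mathbb P(X>tY)\le1/10$, then $\mathbb EX\le10t\,\mathbb EY$ by (a) and Markov's inequality. Apply this to (A) and (B), centred at a label of $J$, with dyadic $M\in[|J|,2|J|)$ and $K\in[|I|,2|I|)$.

Next,

$$\mathrm{Var}\,X_I\lesssim(d_I/|I|)^2\log(2+|I|).\tag{15}$$

Choose $s_0$ with $2^{s_0}\le(|I|+1)/2<2^{s_0+1}$. Pass from one end of $I$ to the other through the averages of its first $1,2,\dots,2^{s_0}$ levels, and then of its last $2^{s_0},\dots,2,1$ levels. Each of the $2s_0+1$ increments has the form $\sum\theta_{il}(x_l-x_i)$. It runs over $4^s$ pairs in a block of size $\lesssim2^s$, with $|\theta_{il}|\le4^{-s}$, and no pair is used twice.

The Hessian of $-\beta\log\Delta$ is $\beta\sum_{i<l}(v_l-v_i)^2/(x_l-x_i)^2$. So (b) bounds the variance by $\beta^{-1}\sum\theta_{il}^2\,\mathbb E(x_l-x_i)^2$. By (a) and (14), each increment contributes $\lesssim(d_I/|I|)^2$, which proves (15). In particular,

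$$\mathbb P(|X_I-d_I|>d_I/2)\lesssim e^{-c\sqrt{|I|}},\qquad\|1/X_I\|_{1+\beta/2}\lesssim1/d_I .\tag{16}$$

For the second bound, normalize $d_I=1$. The density of $X_I$ is $t^\beta\rho(t)$ with $\rho$ log-concave. Half its mass lies in $[1/8,4]$, so $\rho\gtrsim1$ somewhere there. Log-concavity and the normalization then force $\rho\lesssim1$ on $(0,1/32]$, and the bound follows.

Write $I_s=[-2^s,2^s]$, $d_s=d_{I_s}$ and $\gamma_s=2^{-s}d_s$. By (14), $\gamma_s\lesssim\gamma_t$ for $s\le t$.

**(D)** *Let $x,x'$ be local gases whose labels extend to $\pm16R$, where $R=2^{s_*}$. Suppose that $d'_I\asymp d_I$ and $|d_I'-d_I|\lesssim\gamma_s$ for all $I\subset I_s$ and $s\le s_*$. Then there is a coupling with*

$$\mathbb E\sum_{|i|\le R^c}\frac{(g_i-g_i')^2}{g_ig_i'}\lesssim R^{-c}.\tag{17}$$

We combine optimal transport, used for log-gases in [12,13], with a regularity argument for a nonlocal equation, in the spirit of [9]. For $|i|\le R$ put $u_i=x_i-x_i'$ and

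$$F_i=-\sum_{|j|\le R,\ j\ne i}\frac1{x_i-x_j}+U'(x_i),$$

where $U$ is the potential of all levels outside $[-R,R]$, frozen or not. There is a coupling such that

$$\mathbb E\big[u\cdot\Phi(F-F')\big]\le0\tag{18}$$

*simultaneously* for all positive semidefinite matrices $\Phi$ that annihilate constant vectors.

The proof uses the integration by parts of [23]. Let $\xi$ and $\xi'$ be the projections of the two windows on the sum-zero subspace, each with an independent Gaussian of size $\epsilon$ added. The density of a local gas vanishes like a power $\beta$ at the boundary of its polytope, and $F\in L^{1+\beta/2}$ by (16). So the logarithmic gradient of the density of $\xi$ is the projection of $-\beta\,\mathbb E[F\mid\xi]$.

Couple $\xi$ and $\xi'$ by (d), and let $\Theta$ be the Hessian. Given $\xi$ and $\xi'$, sample the two configurations independently. Integration by parts gives

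$$\beta\,\mathbb E[F\cdot\Phi(\xi-\xi')]\le\mathbb E\,\mathrm{tr}\,\Phi(1-\Theta),\qquad\beta\,\mathbb E[F'\cdot\Phi(\xi'-\xi)]\le\mathbb E\,\mathrm{tr}\,\Phi(1-\Theta^{-1}).$$

The sum is nonpositive because $\Theta+\Theta^{-1}\ge2$. Let $\epsilon\to0$ along a weakly convergent sequence of couplings. Uniform integrability gives (18).

Next we bound the outside force. For $r\le R/4$ put $Y_r=U'(x_r)-U'(x_{-r})$. We claim that

$$\|Y_r\|_{1+\beta/4}\lesssim(r/R)^c/\gamma_{s_*}.\tag{19}$$

Let $\varrho$ be the least of the lengths of the four quarters of $[-R/2,R/2]$. Comparing the contributions of each outside level shows that $Y_r\le\min\{1,(x_r-x_{-r})/\varrho\}\,Y_{R/4}$.

Let $\Xi=\sum_{|i|\le R}[U(x_i)-U(\bar x)]$, where $\bar x$ is now the mean of the window. Pairing $x_i$ with $x_{-i}$ for $R/2\le i\le R$ and using convexity gives $\Xi\ge\frac R2\varrho\,Y_{R/4}$. Contracting the window by one half towards $\bar x$ lowers $\sum_i U(x_i)$ by at least $\Xi/2$. A change of variables then gives $\mathbb Ee^{\beta\Xi/2}\le e^{CR^2}$, so $\|\Xi\|_q\lesssim_qR^2$.

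Finally, $\mathbb E[(x_r-x_{-r})/\varrho]\lesssim r/R$ and $\|1/\varrho\|_{1+\beta/2}\lesssim1/d_{s_*}$, by (14) and (16). Hölder's inequality yields (19).

Now define

$$c_{ij}=\frac1{(x_i-x_j)(x_i'-x_j')},\qquad a_{ij}=c_{ij}(u_i-u_j)=\frac1{x_i'-x_j'}-\frac1{x_i-x_j},$$

$$D_s=\mathbb E\sum_{i<j\in I_s}c_{ij}(u_i-u_j)^2,\qquad E_s=\frac1{2^s\gamma_s^2}\,\mathbb E\sum_{i\in I_s}(u_i-\bar u_s)^2,$$

where $\bar u_s$ is the average of $u$ over $I_s$. The hypothesis of (D), together with (a) and (15), gives $\|u_i-u_j\|_q\lesssim_q\gamma_s\sqrt s$ for $i,j\in I_s$ and $s\ge1$. In particular $E_s\lesssim s$. We shall prove, for $1\le s\le s_*-3$, that

$$D_s\lesssim\sum_{s<t\le s_*}2^{-(t-s)/2}E_t+2^{-cs}+4^s(2^s/R)^c,\tag{20}$$

$$E_s\lesssim D_s-D_{s-1}+2^{-s}.\tag{21}$$

For (21), average the inequality $\sum_i(u_i-\bar u_s)^2\le\sum_i(u_i-u_j)^2$ over $j\in I_s\setminus I_{s-1}$. By (16), all these pairs have $c_{ij}\gtrsim d_s^{-2}$, outside an event of probability $\lesssim\exp(-c2^{s/2})$. That event contributes $O(2^{-s})$.

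For (20), let $\varphi_i$ equal one on $I_s$, vanish for $|i|\ge2^{s+1}$, and interpolate linearly in the mean position $\mathbb E(x_i-x_0)$. Write $d_{ij}$ for the mean distance between $x_i$ and $x_j$. By (14),

$$|\varphi_i-\varphi_j|\lesssim d_{ij}/d_t\qquad\text{for }i\in I_{s+1},\ j\in I_t\setminus I_{t-1},\ t>s .\tag{22}$$

Let $\tilde u$ be $u$ minus its average with weights $\varphi_i^2$. The map $u\mapsto\varphi^2\tilde u$ is an admissible $\Phi$. Since $\sum_i\varphi_i^2\tilde u_i=0$, Eqs. (18) and (19) give

$$\mathbb E\sum_{i<j}\tau_{ij}\lesssim4^s(2^s/R)^c,\qquad\tau_{ij}=a_{ij}(\varphi_i^2\tilde u_i-\varphi_j^2\tilde u_j).$$

The pairs inside $I_s$ contribute $D_s$. Every other nonzero term is of the type listed in (22). We bound it below by one of

$$\tau_{ij}\ge-c_{ij}(\varphi_i-\varphi_j)^2|\tilde u_i\tilde u_j|,\qquad\tau_{ij}\ge-|\varphi_i^2-\varphi_j^2|\,|\tilde u_ja_{ij}| .$$

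Use the first when both $|x_i-x_j|$ and $|x_i'-x_j'|$ exceed $\theta d_{ij}$, and the second otherwise. For $\theta$ at most a small constant $\theta_0$, the second case has probability $\lesssim\min(\theta,e^{-c\sqrt{|i-j|}})$. So (16), (22) and Hölder's inequality give

$$-\mathbb E\tau_{ij}\lesssim\frac{\mathbb E(\tilde u_i^2+\tilde u_j^2)}{\theta^2d_t^2}+2^{-t}\sqrt t\,\min\big(\theta,e^{-c\sqrt{|i-j|}}\big)^c .\tag{23}$$

For $|i-j|<2^{s/2}$, take $\theta=\theta_02^{-s/8}$. There are $\lesssim2^{3s/2}$ such pairs, all with $t\le s+2$. The first terms of (23) sum to $\lesssim s2^{-s/4}$, and the second to $\lesssim2^{-cs}$.

For the other pairs, take $\theta=\theta_0$. The second terms again sum to $\lesssim2^{-cs}$. For the first terms, telescoping the averages $\bar u_r$ and using $\gamma_r\lesssim\gamma_t$ gives

$$2^{-t}\,\mathbb E\sum_{j\in I_t}\tilde u_j^2\lesssim\gamma_t^2\,(t-s)\sum_{s<r\le t}E_r .$$

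The pairs with a given $t$ therefore contribute $\lesssim2^{s-t}(t-s)\sum_{s<r\le t}E_r$. Summing over $t$ proves (20).

We finish (D) by hole filling [24]. Take $s_1=\lfloor\delta s_*\rfloor$ and $s_2=2s_1$, with a constant $\delta$ so small that the last term of (20) is $\lesssim2^{-cs_1}$ for $s\le s_2$. Then $D_{s_2}\lesssim s_2$, and for $s_1\le s\le s_2$,

$$D_s\lesssim\sum_{s<t\le s_2}2^{-(t-s)/2}(D_t-D_{t-1})+s_22^{-(s_2-s)/2}+2^{-cs_1}.$$

Put $Z=\sum_{s=s_1}^{s_2}\mu^{s-s_1}D_s$, with $2^{-1/4}\le\mu<1$. Summation by parts gives

$$Z\le C(1-\mu)Z+Cs_2\mu^{s_1}+C2^{-cs_1}/(1-\mu),$$

with $C$ independent of $\mu$. Choosing $\mu$ close to one yields $D_{s_1}\le Z\lesssim R^{-c}$. The nearest-neighbour terms of $D_{s_1}$ give (17).

We apply (D) twice. Take a local gas with labels $|i|\le L$, and first let $x'$ be the same gas with its labels shifted by one. The hypothesis holds with $R\asymp L$, by (14), because $d'_{[i,j]}-d_{[i,j]}=\mathbb Eg_j-\mathbb Eg_i$. Eq. (17) and the Cauchy–Schwarz inequality then give

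$$\mathbb Eg_{i+1}/\mathbb Eg_i=1+O(L^{-c}),\qquad|i|\le L^c .$$

Now take any two local gases of size at least $L$, scaled so that $\mathbb Eg_0=\mathbb Eg_0'=1$. By the last estimate, they satisfy the hypothesis of (D) with $R\asymp L^{c/3}$.

It follows that the normalized spacings of local gases converge, as $L\to\infty$, to one law $\sigma^*$. It has $\mathbb E\sigma_j^*=1$ and inherits (15). Passing to the limit in (17) shows that each local gas satisfies (3) at its centre, with $\sigma^*$ in place of $\sigma$, $\lambda=\mathbb Eg_0$ and $\varepsilon=O(L^{-c})$.

Choose these couplings measurably in the frozen data, on which $\lambda$ depends. Then $\sigma^*$ is independent of $\lambda$. The first part of (C) now gives (I) with $\sigma^*$. The second part and Markov's inequality give (II), since windows with $m\asymp\sqrt n$ cover all but $O(\sqrt n)$ labels.

For (III), suppose that $f$ is log-concave and (3) holds with $\varepsilon\ge8/m$. Put $K=\lfloor1/\varepsilon\rfloor$ and $\lambda_0=\mathbb E(x_{k+K}-x_k)/K$. Apply (15) to $x_{k+K}-x_k$ and to $\sum_{0\le j<K}\sigma_j^*$. It shows that $\lambda/\lambda_0=1+O(\varepsilon^{1/2})$ outside an event of probability $O(\varepsilon^{1/2})$. By (14), $g_k/\lambda_0$ has a bounded second moment, so $\mathbb Eg_k/\lambda_0=1+O(\varepsilon^{1/4})$. Thus (3) holds with $\lambda=\mathbb Eg_k$ and error $O(\varepsilon^{1/4})$.

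To identify $\sigma^*$, take the Gaussian ensemble and drop a point uniformly on $[-\sqrt n,\sqrt n]$. Let $\Psi$ be a bounded continuous function of finitely many ratios $g_{k+j}/g_k$, where $k$ labels the spacing that contains the point. By the semicircle law,

$$\mathbb E\Psi=\sum_k\mathbb E[g_k\Psi_k]\Big/\sum_k\mathbb Eg_k+o(1),$$

where the sums run over a deterministic range of bulk labels. By (III) and uniform integrability, this tends to $\mathbb E[\sigma_0^*\Psi(\sigma^*)]$. By (e) and Palm inversion, it also tends to $\mathbb E[\sigma_0\Psi(\sigma)]$.

Both sequences have long-run average one, so each is determined by its ratios. Their size-biased laws therefore agree, and $\sigma^*$ has the law of $\sigma$. This completes the proof of (I)–(III).

Finally we prove (IV). With labels $-m,\dots,m$, take the log-concave weight

$$f\propto\exp\Big\{-\frac\beta4\sum_ix_i^2-\sqrt m\,S_0\Big\},\qquad\lambda=\mathbb Eg_0 .$$

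Eq. (11) holds equally with $\ell=r_M$ and $\ell'=\ell+\sqrt m$. We have $\sum_i b_ix_i\le\eta$, $\sum_i|b_i|\le1$ and $B(\ell')\lesssim\sqrt m$. So (9) and (11) give

$$M\lesssim1+\sqrt m\,\mathbb E\big[\ell\log(e+\sqrt m/\ell)\big].$$

Take $M$ to be a large constant. Jensen's inequality and (14) show that $\sqrt m\,\lambda\gtrsim1/\log m$.

Now put $\hat x=x/\lambda$, with spacings $\hat g$. Let $\chi(\hat g_{-1},\hat g_0,\hat g_1)\ge0$ be smooth and compactly supported in $(0,\infty)^3$, with $\mathbb E\chi(\sigma)>0$. Apply (4) to the field with $v_1=-v_0=\lambda\chi$ and all other components zero. It gives $\lambda\,\mathbb E[\chi(\beta g_0/2+\sqrt m)]=\mathbb E\Psi_m$, where

$$\Psi_K=\operatorname{div}v+\beta\chi\Big[\frac2{\hat g_0}-\sum_{|l|\le K,\ l\ne0,1}\frac{\hat g_0}{(\hat x_1-\hat x_l)(\hat x_0-\hat x_l)}\Big].$$

This function decreases with $K$ and is $O(K)$. It changes by $O(K\varepsilon)$ when the spacings change by factors $1+O(\varepsilon)$.

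For the Gaussian ensemble the term $\sqrt m$ is absent, and the left side of the identity tends to zero. By (14) and (16), the terms with $|l|>K$ contribute $O(1/K)$; those beyond $\pm m/8$ are bounded by the terms at $\pm m/8$. Hence $\mathbb E\Psi_K(\sigma)\lesssim1/K$.

If our ensemble satisfies (3) with $\lambda=\mathbb Eg_0$ and a small $\varepsilon$, it follows that $\sqrt m\,\lambda\lesssim K^{-1}+K\varepsilon$ for $K\le1/\varepsilon$. Taking $K\asymp\varepsilon^{-1/2}$ gives $\varepsilon\gtrsim(\log m)^{-2}$. By the proof of (III), an arbitrary scale $\lambda$ requires $\varepsilon\gtrsim(\log m)^{-8}$. This proves (IV).

To sum up, the Wigner–Dyson statistics found in [3] for strong even potentials hold, for every $\beta$, in all invariant ensembles that do not favour a more spread-out spectrum. They hold around every level that is far, in label, from the two ends of the spectrum. The mechanism is the identity (7): the pressure exerted by $f$ is paid for by a decrease of the smoothed density, and there are $\log m$ scales over which to share the cost. Our result concerns fixed labels rather than fixed energies, and we have not determined the best exponent $c$. The global universality discussed in [2,3] cannot extend to this class, since fixing the trace already makes the variance of $\mathrm{tr}\,\mathbf H$ vanish.

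---

[1] M. L. Mehta, *Random Matrices*, 3rd ed. (Elsevier, 2004).

[2] E. Brézin and A. Zee, Nucl. Phys. B **402**, 613 (1993).

[3] V. Freilikher, E. Kanzieper and I. Yurkevich, *Theory of random matrices with strong level confinement*, cond-mat/9510002.

[4] L. Pastur and M. Shcherbina, J. Stat. Phys. **86**, 109 (1997).

[5] P. Deift, T. Kriecherbauer, K. T.-R. McLaughlin, S. Venakides and X. Zhou, Comm. Pure Appl. Math. **52**, 1335 (1999).

[6] E. Levin and D. S. Lubinsky, Adv. Math. **219**, 743 (2008).

[7] B. Valkó and B. Virág, Invent. Math. **177**, 463 (2009).

[8] P. Bourgade, L. Erdős and H.-T. Yau, arXiv:1104.2272 and arXiv:1201.2283.

[9] L. Erdős and H.-T. Yau, arXiv:1211.3786.

[10] F. Bekerman, A. Figalli and A. Guionnet, arXiv:1311.2315; F. Bekerman, arXiv:1512.00302; see also M. Shcherbina, J. Math. Phys. **55**, 043504 (2014).

[11] F. Götze and M. Gordin, arXiv:math/0610149; F. Götze and M. Venker, arXiv:1205.0671; M. Venker, arXiv:1209.3178; A. Figalli and A. Guionnet, arXiv:1407.2759.

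[12] M. Erbar, M. Huesmann and T. Leblé, Comm. Pure Appl. Math. **74**, 615 (2021).

[13] T. Assiotis, arXiv:2609.06832.

[14] P. Bourgade and J. Huang, arXiv:2607.07617, for rational $\beta$; for all $\beta$, *Loop equations characterize the Hua–Pickrell, Sine and Airy processes for all $\beta>0$*, arXiv:2612.46321.

[15] S. G. G. Johnston, arXiv:2601.04869.

[16] A. W. Marshall, I. Olkin and B. C. Arnold, *Inequalities: Theory of Majorization and Its Applications*, 2nd ed. (Springer, 2011).

[17] L. Lovász and S. Vempala, Random Struct. Algorithms **30**, 307 (2007).

[18] H. J. Brascamp and E. H. Lieb, J. Funct. Anal. **22**, 366 (1976).

[19] S. G. Bobkov, Ann. Probab. **27**, 1903 (1999).

[20] R. J. McCann, Duke Math. J. **80**, 309 (1995); Adv. Math. **128**, 153 (1997).

[21] E. Kritchevski, B. Valkó and B. Virág, Commun. Math. Phys. **314**, 775 (2012).

[22] P. Biane, Indiana Univ. Math. J. **46**, 705 (1997).

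[23] D. Cordero-Erausquin, Arch. Ration. Mech. Anal. **161**, 257 (2002).

[24] K.-O. Widman, Manuscripta Math. **5**, 299 (1971).
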